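\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AC}{\mathcal A}
\newcommand{\PC}{\mathcal P}
\newcommand{\TC}{\mathcal T}
\newcommand{\cut}{\mathcal C}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{On the Multi-parameter Cinematic Maximal Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study maximal averages over families of plane curves that satisfy the multi-parameter cinematic curvature condition. When the supremum is taken over $d$ parameters, we show that the maximal function is bounded on $L^p$ if and only if $p>d+1$. This solves a problem of Chang, Chen, Guo, Shen, Yang and Zahl, who obtained the range $p>d+2$. We also determine the set of $L^p\to L^q$ bounds up to its boundary. This extends Schlag's theorem on the circular maximal function to any number of parameters, and in particular to the elliptic maximal function. The main step uses the polynomial ham sandwich theorem to control near-tangencies of every order.
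\end{abstract}
\maketitle

\section{Introduction}
In \cite{CCGSYZ}, Chang, Chen, Guo, Shen, Yang and Zahl studied the maximal function
\begin{equation}\label{defM}
Mf(z)=\sup_{u\colon (z,u)\in W'}\int_I|f(t,\gamma(t,z,u))|\,dt,\qquad f\in C_c(\RR^2).
\end{equation}
Here $I$ is a compact interval, $W\subset\RR^n\times\RR^d$ is open, $W'\subset W$ is compact with nonempty interior, and $\gamma\colon I\times W\to\RR$ is smooth. An empty supremum is $0$. We write $w=(z,u)$ and $m=n+d$, and we always assume the \emph{multi-parameter cinematic curvature} condition
\begin{equation}\label{cinematic}
\det\big(\nabla_w\gamma,\ \nabla_w\partial_t\gamma,\ \ldots,\ \nabla_w\partial_t^{m-1}\gamma\big)\neq0\quad\textrm{on }I\times W.
\end{equation}
The bounds in \cite{CCGSYZ} concern $n=2$. We allow any $n\geq2$ and $d\geq1$.

The model example is the family of circles with center $z$ and radius $u\in[1,2]$, for which $(n,d)=(2,1)$. Bourgain \cite{Bourgain} proved that this maximal function is bounded on $L^p$ for $p>2$, and Sogge \cite{Sogge} introduced cinematic curvature in order to treat variable coefficients. The $L^p\to L^q$ bounds were found, up to the boundary, by Schlag \cite{Schlag}; see also Schlag--Sogge \cite{SchlagSogge}, and Lee \cite{Lee} for boundary estimates.

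If $d\geq2$, then curves of the family can be tangent to high order. The basic example is Erdo\u{g}an's elliptic maximal function \cite{Erdogan}, for which $(n,d)=(2,3)$. Lee, Lee and Oh \cite{LLO} showed that it is bounded on $L^p$ for $p>12$, and Zahl \cite{Zahl2} reached the sharp range $p>4$. More generally, \cite{Zahl2} contains an $L^{d+1}$ estimate, with a loss of $\delta^{-\epsilon}$, for averages over $\delta$--neighborhoods of curves. That estimate requires a transversality hypothesis on the fibers $\{z=\mathrm{const}\}$, which does not follow from \eqref{cinematic}. For instance, it fails at $t=0$ for $\gamma=z_1+z_2t+u_1t^2+\dots+u_dt^{d+1}$.

Under \eqref{cinematic} alone, with $n=2$ and $d\geq2$, the best known result is that $M$ is bounded on $L^p$ for $p>d+2$ \cite{CCGSYZ} (see also \cite{CGY}), while it is unbounded for $p<d+1$. Problem 1.1 of \cite{CCGSYZ} asks for the sharp range. Some off-diagonal estimates for ellipses and related families appear in \cite{Erdogan,LLO2}, but to our knowledge the sharp off-diagonal range for \eqref{defM} was not known for any $d\geq2$.

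\subsection{New results}
Our main result answers both the diagonal and the off-diagonal question.

\begin{thm}\label{mainThm}
Let $n\geq2$, $d\geq1$ and $1\leq p,q<\infty$, and suppose that $\gamma$ satisfies \eqref{cinematic}. Then $M$ is bounded from $L^p(\RR^2)$ to $L^q(\RR^n)$ provided that
\begin{equation}\label{range}
q<np\qquad\textrm{and}\qquad\frac{d+1+i}{p}<1+\frac{i(i+1)}{2q},\quad i=0,\ldots,n-1.
\end{equation}
Conversely, if $M$ is bounded from $L^p$ to $L^q$, then $p>d+1$ and all the inequalities in \eqref{range} hold with $\leq$ in place of $<$.
\end{thm}

When $p=q$, the conditions \eqref{range} reduce to $p>d+1$.

\begin{cor}\label{diagCor}
For every $\gamma$ satisfying \eqref{cinematic}, $M$ is bounded from $L^p$ to $L^p$ if and only if $p>d+1$.
\end{cor}

Short arcs of ellipses, written as graphs, satisfy \eqref{cinematic} (see \cite{Zahl2}). So we also have the following.

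\begin{cor}
Let $\mathcal Ef(z)$ be the supremum of the averages of $|f|$ over the ellipses centered at $z$ with semi-axes in $[1/2,2]$, and let $p\leq q<\infty$. Then $\mathcal E$ is bounded from $L^p$ to $L^q$ if $(1/p,1/q)$ is interior to the triangle with vertices $(0,0)$, $(\frac14,\frac14)$, $(\frac29,\frac19)$, and it is unbounded if $(1/p,1/q)$ is outside the closed triangle.
\end{cor}

\begin{rem}
We do not decide what happens when $q>p$ and $(p,q)$ lies on the boundary of the range \eqref{range}.
\end{rem}

The splitting $w=(z,u)$ plays no role in our upper bounds. What we prove is an estimate for measures on the parameter space; for circles, estimates of this kind were studied by Ham, Ko and Lee \cite{HKL}.

\begin{thm}\label{measureThm}
Let $n,d,\gamma$ be as above and let $1\leq p,q<\infty$ satisfy \eqref{range}. Let $\mu$ be a Borel measure on $W'$ such that every ball of radius $\rho$ has measure at most $\rho^n$. Then
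\[
\Big\Vert\int_I|f(t,\gamma(t,\cdot))|\,dt\Big\Vert_{L^q(\mu)}\leq C\norm{f}_{L^p(\RR^2)},
\]
where $C$ is independent of $\mu$ and $f$.
\end{thm}

To deduce the positive half of Theorem \ref{mainThm}, choose a measurable $u(z)$ attaining the supremum in \eqref{defM}, and push a constant multiple of Lebesgue measure forward by $z\mapsto(z,u(z))$. The negative half is proved in Appendix \ref{examplesAppendix}.

\subsection{Proof sketch}
A local smoothing estimate from \cite{CCGSYZ} allows us to work at a single scale $\delta$ and to lose a factor $\delta^{-\epsilon}$. Suppose that a set $E\subset\RR^2$ contains a fraction $\lambda$ of each curve in a collection drawn from a $(k+1)$--dimensional family. Our central estimate, Lemma \ref{bushLem}, says that after a refinement, the curves through any point of $E$ have parameters within about $\lambda^{-k-1}|E|$ of each other. We then slice the parameter space by parallel hyperplanes in a random direction. This lowers $k$ by one, and Lemma \ref{bushLem} limits the number of slices that can use the same point of $E$. Repeating the procedure gives all the vertices of the range \eqref{range}. Slicing is also used in \cite{Zahl2}, where it is the source of the transversality hypothesis. Random slices, as in Marstrand's slicing theorem \cite{Marstrand}, need no such hypothesis.

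For Lemma \ref{bushLem} we use the idea of Zahl's paper \cite{Zahl1} on the Wolff circular maximal function: replace the smooth curves by algebraic ones, and control their near-tangencies with a ham sandwich polynomial, whose zero set each curve can meet only a limited number of times. In \cite{Zahl1} the polynomial is defined on the parameter space. We define it on a space of jets, as in \cite{ESZ,Zahl2}, and following Guth \cite{Guth} we ask it to bisect one box for each tangency. In Guth's argument a box in $\RR^{j+1}$ is met by $j+1$ transverse tubes, whereas ours is met by only two. Our observation is that two suffice, because one can travel throughout the box by moving alternately along translates of the two lifted curves. We apply this at a bounded number of scales, each with its own order of tangency.

\section{Proof of Theorem \ref{measureThm}}
\subsection{Initial reductions}
Implicit constants may depend on $\gamma$, the cutoff functions, the exponents and $\epsilon$. The scale $\delta$ is always small in terms of these.

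Extend $\gamma$ slightly beyond the endpoints of $I$. By a partition of unity it is enough to bound
\[
\AC f(w)=\int f(t,\gamma(t,w))\chi(t,w)\,dt,
\]
where $\chi$ is smooth and supported in a small neighborhood of a point $(t^*,w^*)$. After a translation and the measure preserving map $(t,y)\mapsto(t,y-\gamma(t,w^*))$, we have $t^*=0$ and $\gamma(\cdot,w^*)=0$. By \eqref{cinematic} we may use $w_i=\partial_t^i\gamma(0,w)$, $0\leq i<m$, as coordinates on the parameter space. This changes the hypothesis on $\mu$ only by a constant factor.

Fix a small closed ball $B\subset\RR^m$ about the origin and a small number $0<c\leq1/2$. If $w,w'\in B$, $v=w-w'$ and $h=\gamma(\cdot,w)-\gamma(\cdot,w')$, then
\begin{equation}\label{upper}
h^{(i)}(0)=v_i\quad(i<m),\qquad|h^{(i)}(t)|\lesssim|v|\quad(i\leq m,\ |t|\leq c).
\end{equation}

\begin{defn}
Let $1\leq k\leq m-1$. A finite set $X\subset B$ is \emph{$k$--flat} if every $v\in X-X$ satisfies $|v_l|\leq\delta+\sum_{i<l}|v_i|$ for all $k<l<m$. In particular, every finite subset of $B$ is $(m-1)$--flat.
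\end{defn}

For two points of a $k$--flat set we have $|v|\lesssim\delta+\max_{i\leq k}|v_i|$. By \eqref{upper}, $|h^{(i)}(t)-v_i|\lesssim c|v|$ for $i<m$. Hence we may fix $c$ so small that, for any two points of a $k$--flat set,
\begin{equation}\label{lower}
|v|\lesssim\delta+\max_{0\leq i\leq k}|h^{(i)}(t)|\qquad\textrm{for all }|t|\leq c.
\end{equation}
We take $\chi$ to be supported in $(-c/4,c/4)\times B$.

\begin{defn}
Let $T=\delta\ZZ\cap[-c/2,c/2]$. A \emph{square} is a translate of $[0,\delta)^2$ by an element of $\delta\ZZ^2$, and $Q(w,t)$ is the square containing $(t,\gamma(t,w))$. A \emph{shading} of $X$ is a nonempty set $S\subset X\times T$. Its \emph{density} is $\lambda=\delta\,\#S/\#X$, and we put $E(S)=\bigcup_{(w,t)\in S}Q(w,t)$.
\end{defn}

Some $w$ occurs at least $\lambda/\delta$ times in $S$, so
\begin{equation}\label{trivial}
\lambda\leq1,\qquad|E(S)|\geq\lambda\delta.
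\end{equation}
For $1\leq i\leq n$, define
\[
q_i=(d+1)+(d+2)+\dots+(d+i),\qquad p_i=q_i/i.
\]
We will deduce Theorem \ref{measureThm} from the following discrete estimate.

\begin{lem}\label{discreteLem}
Let $1\leq i\leq\alpha\leq n$ be integers, let $k=\alpha+d-1$, and let $\epsilon>0$. Suppose that $X$ is $k$--flat and that
\begin{equation}\label{ballCondition}
\#(X\cap B(w,\rho))\leq A(\rho/\delta)^\alpha\qquad\textrm{for all }w\in\RR^m,\ \rho\geq\delta.
\end{equation}
Then every shading $S$ of $X$, with density $\lambda$, satisfies
\begin{equation}\label{discreteBound}
\lambda^{q_i}\delta^\alpha\,\#X\lesssim\delta^{-\epsilon}A\,|E(S)|^i.
\end{equation}
\end{lem}

The factor $\delta^{-\epsilon}$ will be removed with the next result, which is Theorem 2.1 of \cite{CCGSYZ} written for $m$ parameters. Let $f_l$ be the Littlewood--Paley piece of $f$ at frequency $2^l$.

\begin{prop}[Chang--Chen--Guo--Shen--Yang--Zahl]\label{smoothingProp}
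Suppose that $m\geq3$, that \eqref{cinematic} holds at the origin, and that $\chi$ is supported sufficiently close to the origin. Then for $p\geq m(m-1)$ and $\epsilon>0$,
\[
\norm{\AC f_l}_{L^p(\RR^m)}\lesssim2^{-l(\frac{m-1}{p}-\epsilon)}\norm{f}_{L^p(\RR^2)}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{measureThm}, assuming Lemma \ref{discreteLem}]
The total mass of $\mu$ is $O(1)$, so the case $q<p$ follows from the case $q=p$. Assume $p\leq q$. Bounded frequencies are handled by Bernstein's inequality. Let $l$ be large and $\delta=2^{-l}$.

We first record an estimate with decay. Put $p_*=m(m-1)$. Sobolev embedding on each $\delta$--cube of $\RR^m$ gives
\[
\norm{F}_{L^{p_*}(\mu)}\lesssim\delta^{(n-m)/p_*}\sum_{|\beta|\leq m}\delta^{|\beta|}\Vert\partial^\beta F\Vert_{L^{p_*}(\RR^m)}.
\]
The function $\partial^\beta\AC f_l$ is a finite sum of operators like $\AC$, with other cutoffs, applied to derivatives of $f_l$ of order at most $|\beta|$. So Proposition \ref{smoothingProp} yields
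\begin{equation}\label{decay}
\norm{\AC f_l}_{L^{p_*}(\mu)}\lesssim\delta^{(n-1)/p_*-\epsilon}\norm{f}_{p_*}.
\end{equation}

Next we claim that for each $\epsilon>0$,
\begin{equation}\label{vertexBound}
\norm{\AC f_l}_{L^{q_i}(\mu)}\lesssim\delta^{-\epsilon}\norm{f}_{p_i},\qquad1\leq i\leq n.
\end{equation}
On each square, let $G$ equal the supremum of $|f_l|$ over the $C\delta$--neighborhood of that square. Then $\norm{G}_{p_i}\lesssim\norm{f}_{p_i}$, since $f_l$ has frequency $O(1/\delta)$. If $C$ is large, then whenever $w,w'\in B$ lie in the same $\delta$--cube,
\[
|\AC f_l(w')|\lesssim\delta\sum_{t\in T}G(t,\gamma(t,w)).
\]
Normalize $\max G=1$, so that $\norm{G}_{p_i}\geq\delta^2$. We may ignore the squares where $G<\delta^2$ and the $\delta$--cubes of $\mu$--measure less than $\delta^{m+2q_i}$. At the cost of a power of $\log(1/\delta)$, we may then replace $G$ by $g1_E$, where $E=\{g\leq G<2g\}$, and keep only the cubes of measure comparable to some number $\omega$. Choose a point of $B$ in each of these cubes. At a further logarithmic cost, keep only those points $w$ for which $Q(w,t)\subset E$ for about $\lambda/\delta$ values of $t$, for some $\lambda$. The resulting set $X$ satisfies \eqref{ballCondition} with $\alpha=n$ and $A\lesssim\delta^n/\omega$. By Lemma \ref{discreteLem},
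\[
(g\lambda)^{q_i}\,\omega\,\#X\lesssim\delta^{-\epsilon}(g^{p_i}|E|)^i\leq\delta^{-\epsilon}\norm{G}_{p_i}^{q_i},
\]
which proves \eqref{vertexBound}.

Let $V_i=(1/p_i,1/q_i)$. By interpolation with the trivial $L^\infty$ bound, \eqref{vertexBound} extends to the convex hull $\Pi$ of $0,V_1,\ldots,V_n$. The point $V_i$ lies on the ray $x=iy$, and the linear form $(d+1+i)x-\frac12i(i+1)y$ equals $1$ at both $V_i$ and $V_{i+1}$. It follows that $(1/p,1/q)\in\Pi$ whenever $p\leq q$ and \eqref{range} holds. The inequalities \eqref{range} are strict, so for small $\theta>0$ we can write
\[
(1/p,1/q)=(1-\theta)V+\theta(1/p_*,1/p_*),\qquad V\in\Pi.
\]
Since $n\geq2$, interpolation with \eqref{decay} gives $\norm{\AC f_l}_{L^q(\mu)}\lesssim2^{-\eta l}\norm{f}_p$ for some $\eta>0$. Now sum in $l$.
\end{proof}

\subsection{Slicing}
We now reduce Lemma \ref{discreteLem} to a statement about the curves passing through a single square.

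\begin{lem}\label{bushLem}
Let $\epsilon>0$, let $X$ be $k$--flat, and let $S$ be a shading of $X$ with density $\lambda$. Put
\begin{equation}\label{defR}
r=\delta^{-\epsilon}\lambda^{-k-1}|E(S)|.
\end{equation}
Then there is a set $S'\subset S$ with $\#S'\gtrsim\#S$ such that $|w-w'|\leq r$ whenever $(w,t),(w',t)\in S'$ and $Q(w,t)=Q(w',t)$.
\end{lem}

Note that $r\geq\delta^{1-\epsilon}$, by \eqref{trivial}.

\begin{proof}[Proof of Lemma \ref{discreteLem}, assuming Lemma \ref{bushLem}]
Suppose that $X_l$ are disjoint subsets of $X$, with shadings $S_l$ of density $\lambda_l$, and that $\sum_l\#S_l\gtrsim\#S$. Then H\"older's inequality gives
\begin{equation}\label{holder}
\lambda^q\,\#X\lesssim\sum_l\lambda_l^q\,\#X_l\qquad(q\geq1).
\end{equation}
We argue by induction on $\alpha$, with $d$ fixed.

\emph{The case $\alpha=1$.} Here $i=1$ and $q_1=k+1$. Write
\[
\Phi(X,S)=\frac{\lambda^{k+1}\delta\,\#X}{|E(S)|},\qquad\textrm{so that}\qquad r=\frac{\delta^{1-\epsilon}\,\#X}{\Phi(X,S)}.
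\]
Suppose for a contradiction that $\Phi(X,S)\geq\delta^{-3\epsilon}A$. Since $\#X\lesssim A/\delta$, we have $r\leq1$. Take $S'$ from Lemma \ref{bushLem}, and split $X$ and $S'$ using a grid of cubes of side $r$ in $\RR^m$. Each square is used by $O(1)$ cubes, so $\sum_l|E(S_l)|\lesssim|E(S)|$. By \eqref{holder}, some piece has $\Phi(X_l,S_l)\gtrsim\Phi(X,S)$. This piece has $\#X_l\lesssim Ar/\delta$, so its radius \eqref{defR} is $O(\delta^{2\epsilon}r)$, and hence at most $\delta^\epsilon r$. We can repeat this step $\lceil1/\epsilon\rceil$ times, since $\Phi$ decreases by only a bounded factor in total. The final radius is at most $\delta$, which is impossible. Thus $\Phi(X,S)<\delta^{-3\epsilon}A$, as required.

\emph{The case $\alpha\geq2$.} Take $S'$ from Lemma \ref{bushLem}. Choose $a\in[0,1]^k$ uniformly at random, and cover $B$ by the $O(1/\delta)$ slabs
\[
\Big\{w\colon\ l\delta\leq w_k-\sum_{j<k}a_jw_j<(l+1)\delta\Big\},\qquad l\in\ZZ,
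\]
that meet it. The part of $X$ in one slab is $(k-1)$--flat. Let $v\in X-X$ with $|v|\geq C\delta$. If the two corresponding points can lie in a common slab, then $|v_j|\gtrsim|v|$ for some $j<k$. Varying $a_j$ shows that they do so with probability $O(\delta/|v|)$. Summing over dyadic distances and using \eqref{ballCondition}, we find that for $w\in X$ and $\rho\geq\delta$, the expected number of points of $X\cap B(w,\rho)$ in the slab of $w$ is $O(A(\rho/\delta)^{\alpha-1})$.

Call $w$ \emph{good} if this number is at most $CA\log(1/\delta)(\rho/\delta)^{\alpha-1}$ for every $\rho\in\{\delta,2\delta,4\delta,\ldots\}$. Only $O(\log(1/\delta))$ radii matter, so by Markov's inequality each $w$ is good with probability at least $1/2$ when $C$ is large. Fix $a$ so that the good points carry at least half of $S'$. Let $X_l$ be the set of good points in the $l$-th slab, and let $S_l=S'\cap(X_l\times T)$; we omit those $l$ for which $S_l$ is empty. Then $X_l$ satisfies \eqref{ballCondition} with exponent $\alpha-1$ and constant $O(A\log(1/\delta))$. For $i\leq\alpha-1$, the induction hypothesis and \eqref{holder} give
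\begin{equation}\label{sliced}
\lambda^{q_i}\delta^\alpha\,\#X\lesssim\delta^{-2\epsilon}A\,\delta\sum_l|E(S_l)|^i.
\end{equation}
There are $O(1/\delta)$ slabs, so this proves \eqref{discreteBound} for $i<\alpha$.

By the choice of $S'$, each square is used by $O(r/\delta)$ slabs. Therefore
\[
\delta\sum_l|E(S_l)|^{\alpha-1}\lesssim r\,|E(S)|^{\alpha-1}=\delta^{-\epsilon}\lambda^{-k-1}|E(S)|^\alpha.
\]
Insert this into \eqref{sliced} with $i=\alpha-1$. Since $q_\alpha=q_{\alpha-1}+k+1$, we obtain \eqref{discreteBound} for $i=\alpha$.
\end{proof}

\begin{rem}
The case $\alpha=1$ of Lemma \ref{discreteLem} is not new: it is a form of the main estimate of \cite{Zahl2}, and for circles it goes back to Wolff \cite{Wolff}. Corollary \ref{diagCor} needs only that case, the random slicing and Proposition \ref{smoothingProp}. The vertices $V_2,\ldots,V_n$ use Lemma \ref{bushLem} again at the slicing steps.
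\end{rem}

\subsection{Algebraic considerations}
Let $\PC$ be the space of real polynomials of degree at most $k$ in one variable, and write $\norm{P}_a=\max_{0\leq i\leq k}|P^{(i)}(a)|$. The next lemma says that a given collection of near-tangencies can be destroyed by deleting a few unit intervals from each curve.

\begin{lem}\label{cuttingLem}
Let $1\leq j\leq k$ and $\Lambda\geq1$, and let $\TC\subset\ZZ\times\PC$ be finite. To each $P\in\PC$ one can assign a set $\cut(P)\subset\ZZ$, with
\[
\#\cut(P)\leq C_{k,\Lambda}(\#\TC)^{1/(j+1)},
\]
so that the following holds. If $(a,P_0)\in\TC$ and $P_1,P_2\in\PC$ satisfy
\begin{equation}\label{tangency}
\norm{P_1-P_0}_a\leq\Lambda,\qquad\norm{P_2-P_0}_a\leq\Lambda,\qquad\max_{[a,a+1]}|(P_1-P_2)^{(j)}|\geq1/2,
\end{equation}
then $a\in\cut(P_1)\cup\cut(P_2)$.
\end{lem}

\begin{proof}
Constants in this proof depend only on $k$ and $\Lambda$. We may assume $\TC\neq\emptyset$. Write $\mathbf JP=(P,P',\ldots,P^{(j-1)})$. To each $(a,P_0)\in\TC$ attach the box
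\[
\big\{(s,\mathbf JP_0(s)+y)\colon s\in[a,a+1],\ y\in[-1,1]^j\big\}\subset\RR^{j+1}.
\]
By the polynomial ham sandwich theorem \cite{StoneTukey,Guth}, there is a nonzero polynomial $Z$ on $\RR^{j+1}$, of degree $D\lesssim(\#\TC)^{1/(j+1)}$, that is positive on half of the volume of each box and negative on the other half.

Let $R$ be a large constant, chosen below. For $P\in\PC$ and $a\in\ZZ$, let $b(P,a)$ be the measure of the set of $y\in[-R,R]^j$ such that $s\mapsto Z(s,\mathbf JP(s)+y)$ has a zero in $[a,a+1]$. For almost every $y$, this function is a nonzero polynomial of degree at most $kD$. Hence
\[
\sum_{a\in\ZZ}b(P,a)\leq2kD(2R)^j.
\]
We will find a constant $\eta>0$ such that \eqref{tangency} implies
\begin{equation}\label{crossing}
b:=b(P_1,a)+b(P_2,a)\geq2\eta.
\end{equation}
The sets $\cut(P)=\{a\colon b(P,a)\geq\eta\}$ then have the required properties.

To prove \eqref{crossing}, translate so that $a=0$. Put $h=P_1-P_2$ and $H=\mathbf Jh$. Choose a constant $C_0\geq1$ that bounds the coordinates of $H$ and of $\mathbf J(P_2-P_0)$ on $[0,1]$, and let $\Omega=[-2C_0,2C_0]^j$. We claim that there is a constant $N_1$ such that
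\begin{equation}\label{generate}
\textrm{each $v\in2\Omega$ is a sum of $N_1$ vectors $H(s)-H(s')$, with $s,s'\in[0,1]$.}
\end{equation}
Indeed, $\deg h\geq j$, so $h',\ldots,h^{(j)}$ are nonzero polynomials of distinct degrees, and hence linearly independent. So there are $s_1,\ldots,s_j\in(0,1)$ for which $H'(s_1),\ldots,H'(s_j)$ span $\RR^j$. By the inverse function theorem, the sums $\sum_{l=1}^j(H(s_l')-H(s_l))$ cover a ball about the origin, and the radius of this ball can be chosen locally uniformly in $h$. The polynomials $h$ allowed by \eqref{tangency} lie in the compact set where $\norm{h}_0\leq2\Lambda$ and $\max_{[0,1]}|h^{(j)}|\geq1/2$, so one radius works for all of them. Adding a bounded number of such sums gives \eqref{generate}. We take $R=(2N_1+3)C_0$.

For $l=1,2$, define $\sigma_l(y)=\sgn Z(0,\mathbf JP_l(0)+y)$. For all $y\in[-R,R]^j$ outside a set of measure $b(P_l,0)$,
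\begin{equation}\label{constantSign}
\sgn Z(s,\mathbf JP_l(s)+y)=\sigma_l(y)\qquad\textrm{for all }s\in[0,1].
\end{equation}
Fix $s\in[0,1]$, and consider those $y$ for which $y$ and $y+H(s)$ both lie in $[-R,R]^j$. By \eqref{constantSign}, $\sigma_1(y)=\sigma_2(y+H(s))$ outside a set of measure at most $b$. Two uses of this identity compare $\sigma_2(y)$ with $\sigma_2(y-H(s')+H(s))$. By \eqref{generate} and our choice of $R$, it follows that
\[
|\{y\in\Omega\colon\sigma_2(y+v)\neq\sigma_2(y)\}|\leq2N_1b\qquad\textrm{for every }v\in2\Omega.
\]
Integrating in $v$, we see that $\{(y,y')\in\Omega^2\colon\sigma_2(y)\neq\sigma_2(y')\}$ has measure $O(b)$. So $\sigma_2$ is constant on $\Omega$ outside a set of measure $O(b)$.

The box attached to $(0,P_0)$ is contained in $\{(s,\mathbf JP_2(s)+y)\colon s\in[0,1],\ y\in\Omega\}$. By \eqref{constantSign}, $\sgn Z$ is constant on this box outside a set of measure $O(b)$. The box has volume $2^j$ and is bisected by $Z$, so $b\gtrsim1$. This is \eqref{crossing}.
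\end{proof}

\begin{rem}
Suppose that each element of $\TC$ is a tangency between two of $N$ given curves, and that each curve takes part in $O(1)$ of these over each unit interval. Then Lemma \ref{cuttingLem} gives $\#\TC\lesssim N^{(j+1)/j}$. This is the exponent in the tangency rectangle bound of \cite{Zahl2}. The argument above needs no separate treatment of curves that lie close to the zero set of $Z$.
\end{rem}

\subsection{Proof of Lemma \ref{bushLem}}
Let $N$ be a large integer, depending only on $k$ and $\epsilon$, to be chosen at the end. Implicit constants may depend on $N$. Put
\[
K=\lceil\delta^{-1/N}\rceil,\qquad\kappa=K^{-1/N},\qquad N'=N-k-1,\qquad L_\nu=\delta K^\nu\quad(0\leq\nu\leq N').
\]
Then $L_{N'}\sim K^{-k-1}$. A \emph{$\nu$--interval} is an interval $[aL_\nu,(a+1)L_\nu)$ with $a\in\ZZ$, and $I_\nu(t)$ is the one containing $t$. For $t\in T$, these intervals lie in $[-c,c]$. Unless stated otherwise, sums and products over $\nu$ run over $0\leq\nu<N'$.

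\medskip
\noindent\emph{Step 1: Regularizing the shading.} For $(w,t)\in S$, let
\[
c_\nu(w,t)=\#\{t'\in I_\nu(t)\colon(w,t')\in S\}.
\]
Thus $c_0=1$. At most $1/L_{N'}$ of the $N'$--intervals meet $T$, so at most $\#S/4$ elements of $S$ have $c_{N'}<\lambda K^{N'}/4$. For each $\nu$, at most $\#S/(4N)$ elements have $c_{\nu+1}>4NKc_\nu$. Discard all of these. On what remains, each ratio $c_{\nu+1}/c_\nu$ lies in $[1,4NK]$, and this range is covered by $O(1)$ intervals of the form $[x,x/\kappa]$. By pigeonholing, there are a set $S_1\subset S$ with $\#S_1\gtrsim\#S$ and numbers $1\leq x_\nu\leq4NK$ such that
\begin{equation}\label{branching}
x_\nu\leq c_{\nu+1}/c_\nu\leq x_\nu/\kappa\quad\textrm{on }S_1.
\end{equation}
The counts $c_\nu$ still refer to $S$. Multiplying the upper bounds in \eqref{branching} gives
\begin{equation}\label{productX}
\prod_\nu(x_\nu/K)\gtrsim\lambda/K.
\end{equation}

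Choose $(w,t)$ uniformly at random from $S_1$. Then choose $(w',t)$ uniformly from the elements of $S_1$ whose square is $Q(w,t)$. Note that $(w',t)$ is also uniformly distributed on $S_1$. Call the triple $(w,w',t)$ \emph{far} if $|w-w'|>r/2$. We will show that
\begin{equation}\label{goal}
\mathbb P\big((w,w',t)\textrm{ is far}\big)\leq1/2.
\end{equation}
This implies the lemma. Indeed, in each square select an element of $S_1$ that has the largest number of elements of $S_1$ from that square within distance $r/2$ in the $w$ variable, and put those elements into $S'$. Then \eqref{goal} gives $\#S'\geq\#S_1/2$.

\medskip
\noindent\emph{Step 2: The order of tangency at each scale.} Consider a far triple, and let $h=\gamma(\cdot,w)-\gamma(\cdot,w')$. We have $|h(t)|\leq\delta$. Put $a_0=\delta$, and $a_i=|h^{(i)}(t)|$ for $1\leq i\leq k$. For $0\leq\nu\leq N'$, let $j_\nu\in\{0,\ldots,k\}$ be the first index $i$ that maximizes $a_iL_\nu^i$, and let $\Delta_\nu$ be the power of two with
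\begin{equation}\label{defDelta}
\Delta_\nu\leq a_{j_\nu}L_\nu^{j_\nu}<2\Delta_\nu.
\end{equation}
Then $\delta\lesssim\Delta_\nu\lesssim1$, $\Delta_0\sim\delta$, and $\Delta_{\nu+1}\lesssim K^{j_{\nu+1}}\Delta_\nu$. By \eqref{lower}, we also have $\Delta_\nu\gtrsim|w-w'|L_\nu^k$. Taking $\nu=N'$ and using $j_{N'}\leq k$, we obtain
\begin{equation}\label{sumJ}
\prod_\nu K^{j_\nu}\gtrsim K^{-k}\Delta_{N'}/\delta\gtrsim K^{-k(k+2)}\,r/\delta.
\end{equation}

By \eqref{upper}, $|h^{(k+1)}|\lesssim|w-w'|\lesssim\Delta_\nu L_\nu^{-k}$. Taylor's theorem now gives a constant $C_1$ such that $|h^{(i)}|\leq C_1\Delta_\nu L_\nu^{-i}$ on $I_\nu(t)$, for all $0\leq i\leq k$ and $0\leq\nu\leq N'$. For each such $i$ and $\nu$, consider the standard grid of intervals of length $4C_1\Delta_\nu L_\nu^{-i}$, and its translate by half that length. In at least one of these two grids, the $i$-th derivatives of $\gamma(\cdot,w)$ and $\gamma(\cdot,w')$ at the left endpoint of $I_\nu(t)$ lie in the same interval. Select such a grid.

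The \emph{type} of the far triple consists of the numbers $j_\nu$ and $\Delta_\nu$ together with the selected grids. There are $O((\log(1/\delta))^N)$ types. Fix one that occurs.

We say that $(w,t),(\tilde w,\tilde t)\in S$ lie in the same \emph{$\nu$--class} if the following holds for every $\nu'$ with $\nu\leq\nu'\leq N'$: we have $I_{\nu'}(t)=I_{\nu'}(\tilde t)$, and for each $0\leq i\leq k$, the $i$-th derivatives of $\gamma(\cdot,w)$ and $\gamma(\cdot,\tilde w)$ at the left endpoint of this interval lie in the same interval of the grid selected for $(i,\nu')$. These classes have three properties:
\begin{itemize}
\item each $\nu$--class $R$ with $\nu<N'$ lies in a single $(\nu+1)$--class $R^+$;
\item the $\nu$--class of $(w,t)$ depends only on $w$ and $I_\nu(t)$;
\item if $(w,w',t)$ has the given type, then $(w,t)$ and $(w',t)$ lie in the same $\nu$--class for every $\nu$.
\end{itemize}
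For $\nu<N'$, call a $\nu$--class $R$ \emph{heavy} if
\[
\#R>(\kappa x_\nu)^{-j_\nu-1}\,\#R^+.
\]

\medskip
\noindent\emph{Step 3: Heavy classes.} We claim that for each $\nu<N'$,
\begin{equation}\label{heavyBound}
\mathbb P\big(\textrm{the triple has the given type and its $\nu$--class is heavy}\big)\lesssim\kappa.
\end{equation}
Fix a $(\nu+1)$--class $R^+$, and write $j=j_\nu$, $L=L_\nu$, $\Delta=\Delta_\nu$. There are at most $(\kappa x_\nu)^{j+1}$ heavy $\nu$--classes in $R^+$. We will assign to each $w$ a set $\cut(w)$ of $O(\kappa x_\nu)$ many $\nu$--intervals, such that
\begin{equation}\label{hit}
I_\nu(t)\in\cut(w)\cup\cut(w')
\end{equation}
for every triple of the given type whose $\nu$--class is a heavy subclass of $R^+$.

If $j=0$, let $\cut(w)$ consist of the $\nu$--intervals of all these heavy classes. Suppose that $j\geq1$. Let $\tau$ be the left endpoint of the $(\nu+1)$--interval of $R^+$, and define
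\[
F_w(s)=\Delta^{-1}\gamma(\tau+Ls,w),\qquad0\leq s\leq K.
\]
In the variable $s$, the $\nu$--intervals become intervals $[a,a+1)$ with $a\in\ZZ$. Let $P_w\in\PC$ be the degree $k$ Taylor polynomial of $F_w$ at $0$.

Suppose that $w$ and $\tilde w$ occur in a common $\nu$--class inside $R^+$, with interval $[a,a+1)$. By definition, the derivatives of $F_w-F_{\tilde w}$ of order at most $k$ are $O(1)$ at $a$. By \eqref{lower}, $|w-\tilde w|\lesssim\Delta L^{-k}$, and so \eqref{upper} gives $|(F_w-F_{\tilde w})^{(k+1)}|\lesssim L$. Hence
\[
\norm{(F_w-F_{\tilde w})-(P_w-P_{\tilde w})}_{C^k[0,K]}\lesssim LK^{k+1}\leq L_{N'}K^k\lesssim K^{-1}.
\]
In particular, $\norm{P_w-P_{\tilde w}}_a\lesssim1$. For a triple $(w,w',t)$ of the given type in this class, \eqref{defDelta} says that $|(F_w-F_{w'})^{(j)}|\geq1$ at the point of $[a,a+1)$ corresponding to $t$. Since $K$ is large, $|(P_w-P_{w'})^{(j)}|\geq1/2$ at that point.

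Now form $\TC$ by taking one pair $(a,P_{\tilde w})$ from each heavy class in $R^+$. We have just verified \eqref{tangency}, with $\Lambda=O(1)$, for the triples in question. So Lemma \ref{cuttingLem} provides sets $\cut(w)=\cut(P_w)$ of cardinality $O(\kappa x_\nu)$ that satisfy \eqref{hit}.

If $(w,t)\in S_1\cap R^+$, then $c_{\nu+1}(w,t)$ is the number of elements of $R^+$ with first coordinate $w$. By \eqref{branching}, at most a fraction $1/x_\nu$ of these lie over $I_\nu(t)$. Consequently,
\[
\#\{(w,t)\in S_1\cap R^+\colon I_\nu(t)\in\cut(w)\}\lesssim\kappa\,\#R^+.
\]
The union of these sets over all $R^+$ has $O(\kappa\,\#S)=O(\kappa\,\#S_1)$ elements. By \eqref{hit}, the event in \eqref{heavyBound} forces $(w,t)$ or $(w',t)$ to lie in this union. Each of the two is uniformly distributed on $S_1$, so \eqref{heavyBound} follows.

\medskip
\noindent\emph{Step 4: The remaining triples.} Suppose that none of the classes of $(w,t)$ is heavy. Then its $0$--class has at most
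\[
Y=\#S\prod_\nu(\kappa x_\nu)^{-j_\nu-1}
\]
elements, and for the triple to have the given type, $(w',t)$ must be one of them. Let $S_1(Q)$ be the set of elements of $S_1$ with square $Q$. The probability that the triple has the given type and no heavy class is at most
\begin{equation}\label{lightBound}
\sum_{Q\colon S_1(Q)\neq\emptyset}\frac{\#S_1(Q)}{\#S_1}\cdot\frac{Y}{\#S_1(Q)}\lesssim\delta^{-2}|E(S)|\prod_\nu(\kappa x_\nu)^{-j_\nu-1}.
\end{equation}
We estimate the product using $x_\nu\lesssim K$ and $j_\nu\leq k$, followed by \eqref{productX}, \eqref{sumJ} and $K^{N'}\geq\delta^{-1}K^{-k-1}$:
\begin{align*}
\prod_\nu(\kappa x_\nu)^{j_\nu+1}&\gtrsim\kappa^{N(k+1)}\,K^{N'}\prod_\nu K^{j_\nu}\prod_\nu(x_\nu/K)^{k+1}\\
&\gtrsim K^{-(k^2+5k+3)}\,\delta^{-2}\,r\,\lambda^{k+1}.
\end{align*}
By \eqref{defR}, the right side of \eqref{lightBound} is $O(K^{k^2+5k+3}\delta^\epsilon)$. Choose $N$ large enough that this is $O(\delta^{\epsilon/2})$.

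Adding \eqref{heavyBound} over $\nu$, and then summing over the types, we conclude that the triple is far with probability
\[
O\big((\log(1/\delta))^N(\delta^{1/N^2}+\delta^{\epsilon/2})\big).
\]
For small $\delta$ this gives \eqref{goal}. Lemma \ref{bushLem} is proved, and with it Theorem \ref{measureThm}.\qed

\appendix
\section{Necessary conditions}\label{examplesAppendix}
Here we prove the second half of Theorem \ref{mainThm}. The examples are of Knapp type, and are modeled on those in \cite{Schlag,Zahl2}. Suppose that $M$ is bounded from $L^p$ to $L^q$. By monotone convergence we may test $M$ on indicator functions of bounded open sets, and on finite positive combinations of them.

Let $w^*=(z^*,u^*)$ be an interior point of $W'$. As before, we may assume that $\gamma(\cdot,w^*)=0$. If $f$ is the indicator function of the $\delta$--neighborhood of $I\times\{0\}$, then $Mf\gtrsim1$ on a ball of radius $\sim\delta$ about $z^*$. Hence $\delta^{n/q}\lesssim\delta^{1/p}$, and so $q\leq np$.

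By \eqref{cinematic}, the $d$ functions $\partial_{u_l}\gamma(\cdot,w^*)$ are linearly independent on every subinterval of $I$. Their Wronskian is therefore nonzero at some interior point of $I$, which we take to be $t=0$. Use the coordinates $w_l=\partial_t^l\gamma(0,w)$, $0\leq l<m$, near $w^*$. The condition on the Wronskian says that $(z,w_0,\ldots,w_{d-1})$ is also a coordinate system there. So on the submanifold $\Sigma=\{w_0=\dots=w_{d-1}=0\}$, the map $(w_d,\ldots,w_{m-1})\mapsto z$ is a local diffeomorphism.

Fix $0\leq i\leq n-1$ and a small constant $c_0$, and let $\ell>0$ be small. Consider the points of $\Sigma$ with
\[
|w_l|\leq c_0\min(1,\ell^{d+i-l}),\qquad d\leq l<m.
\]
Their $z$ coordinates fill a set of measure $\sim\ell^{i(i+1)/2}$. By Taylor's theorem, the corresponding curves satisfy $|\gamma(t,w)|<C\ell^{d+i}$ for $|t|\leq\ell$. Testing $M$ on the indicator function of
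\[
R_{i,\ell}=(\ell/2,\ell)\times(-C\ell^{d+i},C\ell^{d+i})
\]
gives $\ell^{1+i(i+1)/(2q)}\lesssim\ell^{(d+1+i)/p}$. Letting $\ell\to0$, we obtain
\[
\frac{d+1+i}{p}\leq1+\frac{i(i+1)}{2q}.
\]

The case $i=0$ shows that $p\geq d+1$, and it remains to exclude $p=d+1$. When $i=0$, the set of curves above does not depend on $\ell$. Let $f=\sum_\ell\ell^{-1}1_{R_{0,\ell}}$, where $\ell$ runs over $N$ distinct small powers of two. The rectangles are disjoint, so $\norm{f}_{d+1}\sim N^{1/(d+1)}$. On the other hand, $Mf\gtrsim N$ on a fixed set of positive measure. Since $d\geq1$, $M$ is not bounded from $L^{d+1}$ to any $L^q$.

\end{document}
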